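\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Mg}{\overline{\mathcal{M}}_g}
\newcommand{\Sh}{\mathrm{Sh}_G}
\newcommand{\Bun}{\mathrm{Bun}_G}
\newcommand{\sm}{\mathrm{sm}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sew}{Sew}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}

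\begin{document}

\begin{center}\textbf{$G$-SHEAVES ON STABLE CURVES AND\\ THE CONFORMAL BLOCKS COMPACTIFICATION}\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}\textbf{Abstract.} For every simple, simply connected complex group $G$ we define $G$-sheaves on stable curves, and show that they form a flat algebraic stack over $\Mg$. We prove that Proj of the conformal blocks algebra is the moduli space of semistable $G$-sheaves, over every base.\end{quote}

\section{Introduction}

Let $G$ be a simple, simply connected group over $\CC$, and let $g\geq2$. Ramanathan's moduli spaces of semistable $G$-bundles \cite{ram} form a flat projective family over $\mathcal{M}_g$. For vector bundles, the analogous family is extended over $\Mg$ by allowing torsion-free sheaves \cite{pand}. It is an old problem to decide what should replace torsion-free sheaves for a general $G$.

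There are several partial answers. Faltings treated orthogonal and symplectic groups \cite{falt}, and Sun treated $\mathrm{SL}(r)$ \cite{sun}. The singular $G$-bundles of Schmitt and Mu\~noz-Casta\~neda \cite{schmitt,mcs} exist for all $G$, but depend on a representation and are not known to give flat families. Solis \cite{solis} and Balaji \cite{balaji} constructed degenerations of Gieseker type over a disc. Wilson \cite{wilson} stated the goal as a family over $\Mg$ which
\begin{enumerate}
\item is flat and projective;
\item corepresents a moduli problem extending that of semistable $G$-bundles;
\item contains the moduli space of semistable $G$-bundles as a dense open subset.
\end{enumerate}

A canonical candidate is $\Proj\cA$, where $\cA=\bigoplus_k\bV_k^\vee$ is the sheaf of conformal blocks algebras. Finite generation of these algebras is due to Belkale--Gibney and Moon--Yoo in type A \cite{bg,my}, to Wilson in type C \cite{wilson}, and to Zhang--Zhou in all classical types \cite{zz}. In types A and C, Wilson identified each individual fiber of $\Proj\cA$ with a normalized moduli space of singular $G$-bundles. He asked for an interpretation in families. He also pointed out that, as for the Satake compactification, there might be none.

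We give such an interpretation for every $G$. Let $C^\sm$ be the smooth locus of a family of stable curves. A \emph{$G$-sheaf} is a $G$-bundle on $C^\sm$ with a \emph{sewing datum} at each node. A sewing datum joins the two branches by an operator on each integrable highest weight module of the loop group, compatibly with tensor products. For a $G$-bundle defined across the node $xy=t$, these operators are the sewing elements of conformal field theory. In general some of them vanish. Definitions \ref{sewdef}, \ref{sheafdef} and \ref{ssdef} make this precise and define semistability. They use neither global conformal blocks nor a choice of representation.

The local models are finite-dimensional. Deleting the $i$-th vertex of the affine Dynkin diagram gives a semisimple group $L_i$, and in section \ref{models} we attach to it an explicit reductive monoid $M_i\to\bA^1$ with general fiber $L_i$.

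\begin{theorem}\label{stackthm} The $G$-sheaves form an algebraic stack $\Sh\to\Mg$, locally of finite type and with affine diagonal. It has the following properties.
\begin{enumerate}
\item Up to smooth morphisms, $\Sh\to\Mg$ is locally a product of the morphisms $M_i\to\bA^1$, with one factor for each node.
\item It is flat. Its fibers are irreducible and normal, with rational singularities.
\item The stack $\Bun$ of $G$-bundles is open in $\Sh$ and dense in every fiber.
\item For a generically smooth family $C$ over a smooth curve, a $G$-sheaf is the same as a $G$-bundle on $C^\sm$.
\end{enumerate}\end{theorem}

\begin{theorem}\label{mainthm} The semistable $G$-sheaves form an open substack $\Sh^{ss}$ of finite type, and there is a good moduli space morphism
$$\Sh^{ss}\longrightarrow\Proj\cA$$
over $\Mg$. The family $\Proj\cA\to\Mg$ is flat and projective, and its fibers are irreducible and normal with rational singularities. For every scheme $S\to\Mg$, the scheme $\Proj\cA\times_{\Mg}S$ corepresents the functor of semistable $G$-sheaves on the corresponding family of curves.\end{theorem}

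\noindent Thus $\Proj\cA$ meets all three requirements, in every type.

Wilson also asked whether $\Proj\cA$, like the Satake compactification, receives a map from every toroidal compactification. We answer the version of this question for stacks. Toroidal families are defined in section \ref{toroidal}.

\begin{theorem}\label{minthm} Every toroidal family of $G$-bundles is a family of $G$-sheaves if and only if $G$ has type $C_n$ (including $C_1=A_1$), $F_4$ or $G_2$.\end{theorem}

Several ideas come from earlier work. Monoids of operators on integrable modules appear in the work of Kac--Peterson \cite{kp} and Mokler \cite{mokler}. Solis \cite{solis} used an embedding of the loop group to degenerate $\Bun$. The $M_i$ are one-parameter slices of Vinberg's monoids \cite{vinberg}, and they play the role of Faltings' models $XY=YX=t$. Proposition \ref{normalform} is an analogue of the local structure theorem of \cite{blv}. The connection attached to a theta function is discussed in \cite{bzf}. Our treatment of semistability follows the viewpoint of \cite{heinloth,hhj}. We need finite generation in all types, and prove it by the method of \cite{my,zz}.

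\subsection{Organization of the paper}

Sections \ref{background} and \ref{notation} collect known results and fix notation. Section \ref{sewing} studies a single node and puts every sewing datum into a normal form. Section \ref{stack} proves theorem \ref{stackthm}. In section \ref{proofmain} we evaluate conformal blocks on $G$-sheaves, and show that the locus where a given block is nonzero is the quotient of an affine scheme by a reductive group. This gives theorem \ref{mainthm}. Section \ref{toroidal} proves theorem \ref{minthm}.

\section{Background}\label{background}

\subsection{Integrable modules}\label{modules}

A general reference is \cite{kumar}. Fix a maximal torus $T$ and simple roots $\alpha_1,\dots,\alpha_r$. Let $\theta$ be the highest root, with $(\theta,\theta)=2$, and let $\alpha_0$ be the extra affine simple root. The set $P_k$ of dominant weights of level at most $k$ consists of the weights in $k$ times the simplex with vertices
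$$\varpi_0=0,\qquad \varpi_i=\omega_i/\omega_i(\theta^\vee)\quad(1\leq i\leq r).$$

For $\lambda\in P_k$, let $H_{k,\lambda}$ be the irreducible integrable module of $\fg((x))\oplus\CC c$, and $H_{k,\lambda}^\vee$ its graded dual. The degree operator $d\geq0$ has kernel $V_\lambda$, and $X_n=X\otimes x^n$ lowers degrees by $n$. A tensor product $H_{k,\lambda}\otimes H_{k',\lambda'}$ is a direct sum of modules $H_{k+k',\mu}[n]$, where $[n]$ raises degrees by $n\geq0$. The Cartan component $H_{k+k',\lambda+\lambda'}$ occurs with $n=0$. For any $\CC$-algebra $B$, the group $G(B((x)))$ acts projectively on $H_{k,\lambda}\otimes B$, compatibly with these decompositions. We choose lifts to the central extension locally on $\Spec B$ without comment.

Let $L_i\subset G(\CC[x^{\pm1}])$ be the semisimple group with maximal torus $T$ and simple roots $\alpha_j$, $j\neq i$. It is the Levi factor of two opposite parabolic subgroups, with unipotent radicals $N_i^\pm$ and nilradicals $\fn_i^\pm$. Suppose $k>0$ and $k\varpi_i\in P_k$. Let $v\in H_{k,k\varpi_i}$ be a highest weight vector and $v^*$ the dual covector. Then:
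\begin{itemize}
\item the affine flag variety of type $i$ is a formally smooth closed ind-subscheme of $\mathbb{P}(H_{k,k\varpi_i})$, and $u\mapsto uv$ identifies $N_i^-$ with its open subset $\{v^*\neq0\}$;
\item its closed points are the lines $\CC w$ such that $w\otimes w$ lies in the Cartan component \cite{pk}.
\end{itemize}
We also use that the points of $G$ over a local ring are generated by root elements.

\subsection{Conformal blocks}\label{blocks}

Let $C\to S$ be a family of stable curves over an affine base. Let $p$ be a finite set of disjoint sections of $C^\sm$, meeting every component of every fiber, with formal coordinates $z$. For a tuple $\lambda$ of weights indexed by $p$, write $H_{k,\lambda}$ for the tensor product of the corresponding modules. Let $\bV_{k,\lambda}^\vee$ be the module of $\fg\otimes\cO(C-p)$-invariant functionals on $H_{k,\lambda}\otimes\cO_S$.

These modules are locally free of finite rank and commute with base change. They are unchanged by adding a point of weight zero, and they satisfy factorization at nodes \cite{tuy}.

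The stack $\Bun$ is smooth over $S$ with irreducible fibers. \'Etale locally on the base, a $G$-bundle is trivial on $C-p$, so it is given by a tuple $\gamma$ of loops at $p$. The rule $\varphi\mapsto\varphi(\gamma v_\lambda)$, with $v_\lambda$ the highest weight vector, identifies $\bV^\vee_{k,\lambda}$ with the sections of the line bundle of level $k$ and weights $\lambda$ on the stack of $G$-bundles with flags at $p$. These statements are in \cite{bf}, and the identification respects products \cite[Theorem 9.2]{bg}. Up to a line bundle from the base, the determinant of cohomology of a representation is the line bundle whose level is the Dynkin index. For a smooth curve, $\Proj\cA$ is Ramanathan's moduli space \cite{knr}.

\section{Notation}\label{notation}

Test schemes are of finite type over $\CC$, and Artinian algebras are local and finite-dimensional over $\CC$. Fix $\ell>0$ such that each $\ell\varpi_i$ is a weight and every element of $P_{n\ell}$ is a sum of $n$ elements of $P_\ell$. Multiplying $\ell$ if necessary, we assume it is the Dynkin index of a faithful representation $V$. Let $\cD$ be the determinant of cohomology of $V$. Except in proposition \ref{fg}, all levels are multiples of $\ell$.

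We work over a connected affine scheme $S_0$, \'etale over $\Mg$, which we shrink freely in the \'etale topology. It carries sections $p$ as above. Each connected component of the singular locus of $C\to S_0$ is called a node. It is isomorphic to a divisor $\{t=0\}$ of $S_0$, and it has an \'etale neighborhood $D$ which is \'etale over $\{xy=t\}\subset\bA^2_{S_0}$. We call $x,y,t$ \emph{coordinates} at the node. The parameters $t$ of the nodes define a smooth map from $S_0$ to an affine space. Note that $D^\sm=D_x\cup D_y$ and $D_x\cap D_y=D_t$.

For an $S_0$-algebra $B$ in which $t$ is nilpotent, put
$$\cO_B=B[[x,y]]/(xy-t)\ \subset\ K_B=B((x))\times B((y)).$$
A pair $(\sum a_nx^n,\sum b_ny^n)$ lies in $\cO_B$ if and only if
\begin{equation}\label{regular}a_{-n}=t^nb_n\quad\text{and}\quad b_{-n}=t^na_n\qquad\text{for all }n\geq0.\end{equation}

Over an Artinian base $B$, let $U=C^\sm-p$, a smooth affine curve. Every $G$-bundle on $U$ is trivial. The ring $\cO(U)$ is dense in the product of the rings $K_B$ over all nodes, and $B((x))$ is local. We obtain the following approximation property:
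\begin{equation}\label{density}\text{products of root elements of $G(U)$ are dense in }\textstyle\prod_{\text{nodes}}G(K_B).\end{equation}

\section{Sewing data}\label{sewing}

In this section we fix one node.

\subsection{Definition}

Suppose $t$ is nilpotent in $B$. Regard
$$\bH_k=\bigoplus_{\lambda\in P_k}H_{k,\lambda}\otimes H_{k,\lambda}^\vee$$
as a space of operators of finite rank. Let $X\otimes x^n$ act by left multiplication by $X_n$, and let $X\otimes y^n$ act by right multiplication by $-X_{-n}$. This defines a projective action of $\fg\otimes K_B$ and of $G(K_B)$ on $\bH_k\otimes B$, of level $k$ on each branch. The sewing element $\Omega_k=t^d$ of \cite{tuy} is killed by $\fg\otimes\cO_B$, because $X_nt^d=t^nt^dX_n$ and $t^dX_{-n}=t^nX_{-n}t^d$ for $n\geq0$.

Define $\Delta:\bH_{k+k'}\otimes B\to\bH_k\otimes\bH_{k'}\otimes B$ by letting $\Delta\sigma$ act as $t^n\sigma_\mu$ on each summand $H_{k+k',\mu}[n]$ of $H_{k,\lambda}\otimes H_{k',\lambda'}$. This is a map of modules, and $\Delta\Omega=\Omega\otimes\Omega$.

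\begin{definition}\label{sewdef} A sewing datum over $B$ is given, locally on $\Spec B$, by elements $\sigma_k\in\bH_k\otimes B$ for $k=\ell,2\ell,\dots$ such that
$$\Delta\sigma_{k+k'}=\sigma_k\otimes\sigma_{k'}$$
and the entries of $\sigma_\ell$ generate the unit ideal. We identify $(\sigma_k)$ with $(c^{k/\ell}\sigma_k)$ for $c\in B^\times$. The set of sewing data is denoted $\Sew(B)$.\end{definition}

Taking Cartan components expresses $\sigma_{n\ell}$ as a fixed linear function of $\sigma_\ell^{\otimes n}$. So $\sigma$ is determined by the line $B\sigma_\ell$. The group $G(K_B)$ acts on $\Sew(B)$, and each stabilizer contains a congruence subgroup.

\begin{lemma}\label{omega} (i) The $G(K_B)$-set $\Sew(B)$ with its point $\Omega$ is independent of the coordinates.

(ii) If $B$ is Artinian, the stabilizer of $\Omega$ is $G(\cO_B)$.\end{lemma}
\begin{proof} (i) Up to exchanging the branches, a change of coordinates induces continuous automorphisms of $B((x))$ and $B((y))$. Each is the composite of an automorphism of the pointed formal disc and the exponential of a vector field with nilpotent coefficients. The Sugawara construction implements both on $H_{k,\lambda}\otimes B$. Hence the two versions of $\bH_k\otimes B$ are isomorphic modules.

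In each summand, the vectors killed by $\fg\otimes\cO_B$ are the multiples of $\Omega$. For $t=0$ they are the $\fg$-invariants of $V_\lambda\otimes V_\lambda^*$, and the general case follows by induction on the order of nilpotence of $t$. So we may rescale the isomorphism on each summand to preserve $\Omega$. By Nakayama's lemma $\Omega_k$ generates $\bH_k\otimes B$. Therefore the rescaled isomorphism is unique and commutes with $\Delta$.

(ii) Root elements of $G(\cO_B)$ fix $\Omega$. Conversely, let $B=\CC$ and let $(a,b)$ fix $\Omega$. The component $\lambda=0$ shows that $a$ and $b$ have no poles. The components with $\lambda$ fundamental then give $a(0)=b(0)$. The same argument shows that the infinitesimal stabilizer is $\fg\otimes\cO_\CC$. Now induct on the length of $B$, using smoothness of $G$.\end{proof}

\subsection{The local models}\label{models}

Loop rotation normalizes $L_i$. Write the elements of $L_i\rtimes\mathbb{G}_m$ as $\gamma t^d$. For a dominant weight $\mu$ of $L_i$, let $W_\mu$ be the irreducible representation of this group with $d=0$ on the highest weight vector. Then $d\geq0$ on $W_\mu$, and a tensor product of two such representations is a sum of representations $W_\mu[n]$ with $n\geq0$. Thus we may define
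$$M_i=\Spec\bigoplus_\mu\CC[t]\otimes\End(W_\mu)^*,$$
using the multiplication of matrix coefficients. A point of $M_i$ is a value of $t$ together with endomorphisms of the $W_\mu$ that are compatible with tensor products, a shift $[n]$ contributing the factor $t^n$. For example, $M_0=G\times\bA^1$. For $G=\mathrm{SL}(2)$, the monoid $M_1$ consists of the $2\times2$ matrices, and $t$ is the determinant.

\begin{lemma}\label{monoid} The map $t:M_i\to\bA^1$ is flat of finite type. Its total space and its fibers are normal varieties with rational singularities. The map
$$L_i\times L_i\times\bA^1\to M_i,\qquad(\gamma_1,\gamma_2,t)\mapsto\gamma_1t^d\gamma_2$$
is injective on functions modulo every power of $t$.\end{lemma}
\begin{proof} Flatness is clear. The invariants of a maximal unipotent subgroup of $L_i\times L_i$ form the monoid algebra of the dominant weights over $\CC[t]$. Finite generation, integrality, normality and rationality of singularities can all be checked on these invariants \cite{popov}. Modulo $t$, the last map is nonzero on each $\End(W_\mu)^*$. These are pairwise distinct irreducible modules, so it is injective modulo $t$. By flatness it is injective modulo $t^n$.\end{proof}

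Let $v$ be the highest weight vector of $H_{\ell,\ell\varpi_i}$, and put $f_i(\sigma)=v^*\sigma v$. The central extension of $L_i$ acts on $v$ by a character. Twisting by the $(-k/\ell)$-th power of this character makes $H_{k,\lambda}$ a sum of representations $W_\mu[n]$, with finitely many for each $n\geq0$. Its subspace of $\fn_i^+$-invariants is $W_{\lambda-k\varpi_i}$. The dominant chamber of $L_i$ is spanned by the $\varpi_j-\varpi_i$, so every $W_\mu$ arises in this way for all large $k$.

Consequently a point $m\in M_i(B)$ acts on each $H_{k,\lambda}\otimes B$, compatibly with tensor products. We always assume that $m$ lies over the given element $t$. When $t$ is nilpotent, these operators form a sewing datum $\sigma_m$, with $\sigma_mv=v$ and $v^*\sigma_m=v^*$.

The point $m$ also defines a $G$-bundle $E_m$ on $D^\sm$. Write $m=\gamma(x)t^d$ over $B[1/t]$, and glue the trivial bundles on $D_x$ and $D_y$ by $e_x=\gamma(x)e_y$. For a representation $W$ of $G$, a \emph{universal section} of $E_m(W)$ is the pullback of a section over the smooth locus of the family $\{xy=t\}\subset\bA^2\times M_i$. That locus is quasi-affine, so the universal sections generate $E_m(W)$.

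\subsection{Normal form}

\begin{proposition}\label{normalform} Let $B$ be of finite type, with $t$ nilpotent, and let $\sigma\in\Sew(B)$.

(i) If $f_i(\sigma)$ is a unit, then $\sigma=u\,\sigma_m\,u'$ for unique $u\in N_i^-(B)$, $m\in M_i(B)$ and $u'\in N_i^+(B)$.

(ii) If $B$ is Artinian, then $\sigma$ is a $G(K_B)$-translate of some $\sigma_m$.\end{proposition}

\noindent Here $u'$ acts on the right, as a loop in $y=1/x$. The proposition shows that replacing $\ell$ by a multiple does not change $\Sew$.

\begin{proof} (i) Scale $\sigma$ so that $f_i(\sigma)=1$. Let $\Lambda$ be the highest weight of $H_\Lambda=H_{\ell,\ell\varpi_i}$. On a tensor product of two irreducible modules, $\sigma\otimes\sigma$ acts as $\Delta\sigma$. So it preserves the Cartan component, and it commutes with the Casimir tensor $\mathsf{C}$ of the affine algebra extended by $d$. Contracting the first factor of $\mathsf{C}$ with $v$ and $v^*$ gives the element $h$ of the Cartan subalgebra dual to $\Lambda$. On an irreducible module, the eigenspace of the largest eigenvalue of $h$ is the space of $\fn_i^+$-invariants.

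\textbf{Step 1.} Suppose $w\in H_\Lambda\otimes B$ has $v^*(w)=1$ and $w\otimes w$ lies in the Cartan component. We claim that $w=uv$ for a unique $u\in N_i^-(B)$. For reduced $B$ this follows from section \ref{modules}. By induction and formal smoothness, we may then assume $w=v+w'$, where $w'$ has coefficients in a square-zero ideal. Now $\mathsf{C}$ acts on $v\otimes w'+w'\otimes v$ by $(\Lambda,\Lambda)$. Applying $v^*$ to the first factor gives
$$\big((\Lambda,\Lambda)-h\big)w'\in\fn_i^-v\otimes B.$$
The operator on the left is invertible on $\ker v^*$ and preserves $\fn_i^-v$. So $w'\in\fn_i^-v\otimes B$, which proves the claim.

\textbf{Step 2.} Apply step 1 to $\sigma v$, and its dual to $v^*\sigma$. This determines $u$ and $u'$, and reduces us to the case $\sigma v=v$, $v^*\sigma=v^*$. Let $H$ be any irreducible module. Contract the identity $\mathsf{C}(\sigma\otimes\sigma)=(\sigma\otimes\sigma)\mathsf{C}$ on $H_\Lambda\otimes H$ with $v$ and $v^*$. We find that $\sigma$ commutes with $h$.

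Hence $\sigma$ restricts to an endomorphism $m_\mu$ of the invariants $W_\mu\subset H_{k,\mu+k\varpi_i}$. Tensoring with $v$ shows that $m_\mu$ does not depend on $k$. The space $W_\mu\otimes W_{\mu'}$ lies in the $\fn_i^+$-invariants of a tensor product, so the $m_\mu$ are compatible with tensor products. They define $m\in M_i(B)$. By construction, $\sigma$ and $\sigma_m$ agree on all $\fn_i^+$-invariants.

\textbf{Step 3.} Let $e\in H$. As an $\fn_i^+$-module, $H_{n\Lambda}^\vee$ is generated by $v^*$, and its relations involve $\alpha_i$ more than $n$ times. For large $n$ these relations kill $e$. So $v^*\mapsto e$ extends to a map of $\fn_i^+$-modules of finite rank. In other words, there is an invariant $\tilde e\in H_{n\Lambda}\otimes H$ with $(v^*\otimes1)\tilde e=e$. Then
$$\sigma e=(v^*\otimes1)(\sigma\otimes\sigma)\tilde e=(v^*\otimes1)(\sigma_m\otimes\sigma_m)\tilde e=\sigma_me.$$

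(ii) Some component $\sigma_{\ell,\lambda}$ is nonzero modulo the maximal ideal. By irreducibility, after a translation its entry between the highest weight vector and covector is a unit. These entries are multiplicative in $(k,\lambda)$, and a multiple of $(\ell,\lambda)$ is a sum of pairs $(\ell,\ell\varpi_i)$. So some $f_i$ is a unit, and (i) applies.\end{proof}

\subsection{Comparing two models}

In the next two lemmas $m\in M_i(B)$ and $m'\in M_j(B)$. The two models may use different coordinates. The first lemma bounds the poles of an isomorphism that preserves sewing data.

\begin{lemma}\label{poles} Let $B$ be Artinian, and let $a\in G(K_B)$ satisfy $a\sigma_m=\sigma_{m'}$. If $\xi$ and $\eta$ are universal sections of $E_m(W)$ and $E_{m'}(W^*)$, then $\langle\eta,a\xi\rangle\in\cO_B$.\end{lemma}
\begin{proof} For $i=j=0$ this follows from lemma \ref{omega}(ii). The statement is symmetric, so it suffices to deduce the case $(i,j)$ from the case $(0,j)$.

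Write $a$ as a product of root elements, and expand their parameters in a $\CC$-basis of $B$. Replacing the basis elements by variables exhibits $a$ as a $B$-point of a family of loops over an affine space $\bA$. Suppose $t^n=0$ in $B$. Let $Q$ be the subscheme of $\bA\times(M_i\times_{\bA^1}S_0)$ where $t^n=0$ and $f_j(a\sigma_m)$ is invertible. Over $Q$ we have $a\sigma_m=u\sigma_{m'}u'$ by proposition \ref{normalform}. At the given $B$-point, $u=u'=1$ and $m'$ is the given point. Absorbing $u$ and $u'$ into $a$, we see that the whole situation is pulled back from $Q$.

By (\ref{regular}), the assertion is that certain functions on $Q$ vanish. By lemma \ref{monoid}, we may check this at Artinian points where $m=\gamma_1t^d\gamma_2$. Over $L_i\times L_i\times\bA^1$ the transition function of $E_m$ is $\gamma_1(x)\gamma_2(1/y)$. Changing the two trivializations by these factors turns $E_m$ into the trivial bundle and $\sigma_m$ into $\Omega$. The section $\xi$ then extends across the node by normality. Both sides are linear over $\cO_B$, so we are in the case $i=0$.\end{proof}

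The second lemma shows that the bundle determines the sewing datum when $t$ is a nonzerodivisor.

\begin{lemma}\label{rigid} Let $B$ be of finite type, with $t$ a nonzerodivisor. Let $D$ be an affine \'etale neighborhood of the node over $B$. The following hold modulo every power of $t$.

(i) Every section of $\ad E_m$ over $D^\sm$ lies in the infinitesimal stabilizer of $\sigma_m$.

(ii) Every isomorphism $\psi:E_m\to E_{m'}$ over $D^\sm$ carries $\sigma_m$ to $\sigma_{m'}$.\end{lemma}
\begin{proof} We work over the $t$-adic completion $\hat B$, which has no $t$-torsion.

(i) We need $\xi\sigma_m=k\chi\sigma_m$ in each level $k$, for a scalar $\chi$. It suffices to prove this after inverting $t$, since the entry $f_i$ then shows $\chi\in\hat B$. For a universal section it holds because $\sigma_m$ acts as $\gamma t^d$. The sections $x^n\xi$ and $y^n\xi$ are again universal, so by continuity it holds for every multiple of $\xi$ by a function. These multiples span all sections after inverting $t$.

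(ii) Put $\sigma'=\psi^{-1}\sigma_{m'}$. Over $\hat B[1/t]$ the operator $\sigma_m$ is invertible, and it is block diagonal with finite blocks. For $X\in\fg[x^{\pm1}]$ and large $n$, the element $t^nX$ in the trivialization on $D_x$ extends to a section of $\ad E_m$. By (i), this section stabilizes both $\sigma_m$ and $\sigma'$. Thus on each $H_{k,\lambda}$ the matrix $\Psi=\sigma'\sigma_m^{-1}$ satisfies $[X,\Psi]\in\hat B[1/t]\Psi$. As $\fg[x^{\pm1}]$ is perfect, $[X,\Psi]=0$. Hence $\Psi$ preserves the highest weight line and is a scalar $c(k,\lambda)$. Exchanging $m$ and $m'$ shows that this scalar is a unit.

Both $\sigma_m$ and $\sigma'$ are compatible with tensor products, so $c$ is multiplicative on all summands. Cartan components show that $c$ extends to a character of the lattice of pairs $(k,\lambda)$. If $\lambda(\alpha^\vee)>0$ for a simple root $\alpha$, then $V_{2\lambda-\alpha}\subset V_\lambda\otimes V_\lambda$. So this character is trivial on roots, and
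$$c(k,\lambda)=c_0^{k/\ell}\lambda(\zeta)$$
for a locally constant function $\zeta$ from $\Spec\hat B[1/t]$ to the center of $G$.

To show $\zeta=1$, replace $\hat B$ by its image in a nonzero factor of $\hat B[1/t]$ on which $\zeta$ is constant. The entries of $\sigma'_\ell$ and of $\sigma_{m,\ell}$ both generate the unit ideal, so $c_0\in\hat B^\times$. Thus $(\zeta\psi_x,\psi_y)$ carries $\sigma_m$ to $\sigma_{m'}$.

Suppose $\zeta$ acts nontrivially on an irreducible $W$. For universal sections $\xi,\eta$, the function $F=\langle\eta,\psi\xi\rangle$ extends over $D$, because $t,x+y$ is a regular sequence. So its expansion $(F_x,F_y)$ satisfies (\ref{regular}). By lemma \ref{poles}, applied to all Artinian quotients of $\hat B$, so does $(\zeta F_x,F_y)$. Hence so does $(F_x,0)$. Since $t$ is a nonzerodivisor, $F_x=0$. This is impossible, as the universal sections generate. Thus $\zeta=1$ everywhere. As before $c_0$ is then a unit of the original ring $\hat B$, and $\sigma'=\sigma_m$.\end{proof}

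\section{The stack of $G$-sheaves}\label{stack}

\subsection{$G$-sheaves and semistability}

Over an Artinian base $B$, a \emph{sewing datum on a bundle $E$} at a node is a $G(K_B)$-equivariant map from the set of trivializations of $E$ over $K_B$ to $\Sew(B)$.

\begin{definition}\label{sheafdef} A $G$-sheaf $\cE=(E,\sigma)$ on a family of stable curves $C\to S$ consists of
\begin{itemize}
\item a $G$-bundle $E$ on $C^\sm$;
\item a sewing datum on $E$ at each node over each Artinian point of $S$, compatible with maps of Artinian points.
\end{itemize}
We require that, \'etale locally on $S$, each node has a \emph{chart}. This is a point $m\in M_i(S)$ and an isomorphism $(E,\sigma)\cong(E_m,\sigma_m)$ on the smooth locus of an \'etale neighborhood of the node.\end{definition}

The existence of charts is the analogue of local triviality. Over an Artinian base it is automatic, by proposition \ref{normalform} and (\ref{density}). The $G$-sheaves satisfy \'etale descent, so they form a stack $\Sh$. A $G$-bundle on $C$ gives a $G$-sheaf, whose sewing datum is $\Omega$ in any trivialization over $\cO_B$.

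Let $\cE$ be a $G$-sheaf on a single curve $C_0$. Choose a finite set $p$ of smooth points meeting each component, and a trivialization of $E$ on $U=C_0^\sm-p$. Then $\cE$ is given by loops $\gamma$ at $p$ and sewing data at the nodes. It determines, up to a scalar, a \emph{Pl\"ucker vector}
$$w=\gamma v_0\otimes\sigma_\ell\ \in\ \bigotimes_pH_{\ell,0}\otimes\bigotimes_{\text{nodes}}\bH_\ell.$$
The group of constant changes of trivialization, with one copy of $G$ for each component of $C_0$, acts linearly on this space.

\begin{definition}\label{ssdef} The $G$-sheaf $\cE$ is unstable if, for some $p$ and some trivialization, there is a tuple $\nu$ of one-parameter subgroups of $G$, one for each component, with $\lim_{q\to0}\nu(q)w=0$. Otherwise $\cE$ is semistable.\end{definition}

\subsection{Isomorphisms}

\begin{proposition}\label{isom} The isomorphisms between two $G$-sheaves over $S$ are represented by an affine $S$-scheme of finite type.\end{proposition}
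\begin{proof} We work \'etale locally on $S$, with charts for both $(E,\sigma)$ and $(E',\sigma')$. For large $n$, choose sections $e_a$ generating $E(V)(n)$ and sections $e'_b$ generating $E'(V^*)(n)$ on $C^\sm$. Multiply them by generators of a high power of the ideal of the nodes, increasing $n$. We may then assume that near each node they are linear combinations of universal sections.

Let $\psi$ be an isomorphism of $G$-sheaves over $S'\to S$. We claim that $F=\langle e'_b,\psi e_a\rangle$ extends across the nodes. For some $N$, the section $(x+y)^NF$ extends across a given node. By lemma \ref{poles}, it is divisible by $(x+y)^N$ over every Artinian subscheme of $S'$. The claim follows from Krull's intersection theorem in the local rings of $C_{S'}$.

Let $I$ be the functor of all isomorphisms $E\to E'$ for which these pairings extend. It is a subfunctor of the vector bundle of matrices with entries in $H^0(C,\cO(2n))$. The conditions on a matrix are that it factor through a map $E(V)\to E'(V)$, and that this map lie in the closed subscheme of isomorphisms of $G$-bundles. They can be tested on the complement of an ample relative divisor through the nodes. The coordinate ring of that complement is projective over $\cO_S$, so the conditions are closed. Thus $I=\Spec B$ is affine of finite type.

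At a given node, preservation of the sewing data is a closed condition modulo each power of $t$. It defines an ideal $J\subset\hat B$. By lemma \ref{rigid}(ii), applied to $B$ modulo its $t$-power torsion, $J$ lies in the $t$-power torsion of $\hat B$. This equals the $t$-power torsion of $B$, so $J$ is an ideal of $B$. In a Noetherian ring, an element which is killed by a power of $t$ and divisible by every power of $t$ is zero. Hence $J$ cuts out exactly the isomorphisms preserving the sewing data at this node. Intersect over all nodes.\end{proof}

\subsection{An atlas}

\begin{lemma}\label{globalize} Let $S\to S_0$ be normal, with $C_S$ generically smooth, and let $s\in S$ be a closed point. At each node, suppose given a $G$-bundle on $D^\sm$ which is trivial on $D_x$ and on $D_y$. Over an \'etale neighborhood of $s$, there is a $G$-bundle on $C^\sm$ isomorphic to the given bundles on \'etale neighborhoods of the nodes.\end{lemma}
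\begin{proof} Push the associated vector bundles forward from $D^\sm$ to $D$. The results are coherent, because $D$ is normal and the node has codimension two. They form a lax symmetric monoidal functor on representations of $G$.

Over $\cO_{S,s}/\fm^n$ the sets $D_x$ and $D_y$ are disjoint. So the given trivializations glue this functor to the functor $W\mapsto W\otimes\cO$ on $C^\sm$, compatibly in $n$. Grothendieck's existence theorem gives a lax monoidal functor to coherent sheaves on the curve over $\hat\cO_{S,s}$. On the completed local ring at each closed point, it is the trivial functor or the given one. By flat descent it defines a $G$-bundle on the smooth locus, which has the required form on the punctured completed local rings at the nodes.

Artin approximation gives isomorphisms with the given bundles on \'etale neighborhoods of the nodes. The bundle, the neighborhoods and the isomorphisms are data of finite presentation. A second application of Artin approximation therefore produces such data over an \'etale neighborhood of $s$.\end{proof}

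\begin{proposition}\label{atlas} Let $\cE_0$ be a $G$-sheaf on a fiber $C_0$ of $C\to S_0$. Choose a chart of type $i(e)$ at each node $e$, and let $M$ be the pullback of $\prod_eM_{i(e)}$ to $S_0$. There is a scheme $Q$, smooth over $M$, and a smooth morphism $Q\to\Sh$ whose image contains $\cE_0$. The charts of the family over $Q$ are the projections to the $M_{i(e)}$.\end{proposition}
\begin{proof} Lemma \ref{globalize} gives a $G$-sheaf with these charts over an \'etale neighborhood $M'$ of the point of $M$ defined by $\cE_0$. By (\ref{density}), its fiber at that point is isomorphic to $\cE_0$ away from $p$. Trivialize it on the formal discs at $p$, and reglue by constant loops so that this fiber is $\cE_0$.

Choose a family of loops over an affine space $\bA$, equal to $1$ at the origin, whose derivative there surjects onto $\bigoplus_pz^{-n}\fg[[z]]/\fg[[z]]$. A product of exponentials of nilpotent elements will do. Regluing by this family gives a $G$-sheaf $(E,\sigma)$ over $Q=M'\times\bA$.

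Let $F$ be the coherent pushforward of $\ad E$ to the curve $\pi:C_Q\to Q$. Differentiating the loops gives a map from the relative tangent sheaf of $Q/M'$ to $R^1\pi_*F$. The latter commutes with base change, and its fiber at $q$ is the cokernel of
\begin{equation}\label{h1}H^0(C_q-p,F_q)\to\bigoplus_p\fg((z))/\fg[[z]].\end{equation}
For large $n$ our map is surjective at the base point. Shrink $Q$ so that it is surjective everywhere.

By proposition \ref{isom}, it remains to check the lifting criterion for a small extension $B\to B/J$ of Artinian algebras. Let $\cE'$ be a $G$-sheaf over $B$ whose reduction is pulled back along a map $\Spec B/J\to Q$. Lift the formal trivializations given by the charts. By proposition \ref{normalform}, we may adjust the lifts so that each sewing datum of $\cE'$ is $\sigma_m$, for a lift $m$ of the given chart. Since $Q\to M$ is smooth, we can lift the map to $\Spec B\to Q$ with these values of $m$. Let $\cE$ be the resulting $G$-sheaf.

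The given isomorphism lifts to an isomorphism of the bundles of $\cE$ and $\cE'$ over the affine curve $U$. At each node it matches the sewing data up to an element of $J\otimes\fg\otimes K_\CC$. Since $\cO(U)$ is dense and stabilizers are open, we can correct it to match them exactly. Its polar part at $p$ then lies in $J$ tensored with the target of (\ref{h1}). By lemma \ref{rigid}(i), we are free to change the isomorphism by the source of (\ref{h1}). What remains is removed by moving $\Spec B\to Q$ in the direction of $\bA$.\end{proof}

\subsection{Conclusion of proof of theorem \ref{stackthm}}\label{arcs}

Propositions \ref{isom} and \ref{atlas} prove algebraicity and part 1. The map $\Bun\to\Sh$ is fully faithful, by lemma \ref{omega}(ii) and the extension argument in proposition \ref{isom}. It is formally \'etale by proposition \ref{normalform} with $i=0$. Hence it is an open immersion. It contains the points with charts of the form $\gamma_1t^d\gamma_2$, so it is dense in every fiber by lemma \ref{monoid}. Parts 2 and 3 now follow from that lemma and the irreducibility of the fibers of $\Bun$.

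For part 4, lemma \ref{rigid}(ii) reduces us to finding charts for an arbitrary $G$-bundle $E$ on $C^\sm$. \'Etale locally $t=q^n$, with $q$ a uniformizer of the base. The henselization of $C$ at the node is the quotient by $\mu_n$ of a regular surface with coordinates $x^{1/n},y^{1/n}$, whose product is $q$. The pullback of $E$ extends equivariantly over the origin \cite[Th\'eor\`eme 6.13]{cts}. As $\mu_n$ is linearly reductive, the extension is the constant equivariant bundle attached to a homomorphism $\mu_n\to T$. Extending this homomorphism to a cocharacter, we see that $E$ is glued from trivial bundles on $D_x$ and $D_y$ by an element $q^\nu\in T$.

We may change $\nu$ by the Weyl group and by $n$ times any cocharacter. So we may assume $\alpha_j(\nu)\leq0$ for $j\geq1$ and $n+\theta(\nu)\geq0$. Choose $i$ to minimize $\varpi_i(\nu)$. On $W_\mu$, the diagonal operator $q^\nu t^d$ has its least valuation on the highest weight vector. This valuation is $\mu(\nu)$, which is nonnegative because $\mu$ is a nonnegative combination of the $\varpi_j-\varpi_i$. Thus $q^\nu t^d$ is a regular point of $M_i$, and gives a chart.\qed

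\section{Proof of theorem \ref{mainthm}}\label{proofmain}

We continue to work over $S_0$. Write $A=\bigoplus_nA_n$, where $A_n=\bV_{n\ell}^\vee=H^0(\Bun,\cD^n)$. Then $\Proj A=\Proj\cA$. By theorem \ref{stackthm}, the stack $\Sh$ is normal and irreducible, and the complement of $\Bun$ has codimension at least two.

\subsection{Finite generation}

\begin{proposition}\label{fg} The algebra $R=\bigoplus_{k,\lambda}\bV^\vee_{k,\lambda}$ is finitely generated over $\cO(S_0)$.\end{proposition}
\begin{proof} \textbf{Smooth curves.} First take one smooth connected curve, of any genus $g'$, with $n$ points. Forgetting points amounts to taking torus invariants, so we may assume $n$ is large. Then $R$ is the Cox ring of the stack $\mathcal{P}$ of bundles with flags \cite{ls}. The anticanonical bundle of $\mathcal{P}$ has level $2h^\vee$ and weight $2\rho$ at each point, where $h^\vee$ is the dual Coxeter number. We use the following standard result: for the corresponding parabolic weights $\rho/h^\vee$, the semistable locus has a projective good moduli space $X$, to which a power of this line bundle descends as an ample bundle (\cite[\S9]{teleman}; see also \cite{kumar}).

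A point of $\mathcal{P}$ which is not stable has a reduction to a maximal parabolic $P$ with
$$\deg E_P(\fg/\mathfrak{p})+\sum_{j=1}^n\sum_\beta(\beta,\rho)/h^\vee\leq0.$$
Here $\beta$ runs over the roots in $\fg/\mathfrak{p}$, measured with respect to the $j$-th flag. By Riemann--Roch, such reductions with fixed degree and relative positions sweep out a locus of codimension at least
$$(g'-1)\dim G/P-\deg E_P(\fg/\mathfrak{p})+\sum_{j=1}^n\#\{\beta<0\}.$$
Every positive root satisfies $1/3\leq(\beta,\rho)\leq h^\vee-1$. Hence this number is at least $(n/(3h^\vee)-1)\dim G/P$, which is at least two for large $n$.

A stable point has a finite automorphism group. A noncentral automorphism of finite order is noncentral in every fiber, so it imposes a condition on each of the $n$ flags. Outside codimension two in $\Bun$, automorphism groups have bounded dimension. So for large $n$, the stable points with only central automorphisms have complement of codimension at least two, in $\mathcal{P}$ and hence in $X$.

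It follows that $-K_X$ is $\mathbb{Q}$-Cartier and ample. Locally $X$ is a reductive quotient of a smooth variety, so it is log terminal \cite{schoutens}. Therefore $X$ is a Mori dream space \cite[Corollary 1.3.2]{bchm}, up to a small $\mathbb{Q}$-factorialization. A line bundle on $\mathcal{P}$ with a nonzero section descends to a divisor class on $X$. So $R$ is finitely generated.

\textbf{Nodal curves.} Factorization filters $R$ by the weights at the nodes. The associated graded algebra is the subalgebra of the tensor product of the algebras of the normalized components in which the levels agree and the two weights at each node are dual \cite{manon}. This is a ring of torus invariants, so $R$ is finitely generated.

\textbf{Families.} Let $S\subset S_0$ be an integral closed subscheme. By the Lefschetz principle, the generic fiber of $R_S$ is finitely generated. Choose a finitely generated graded subalgebra $R'\subset R_S$ with the same generic fiber. After shrinking $S$, it is flat with reduced fibers.

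The elements of $R_S$ are functions on a torus torsor over $\mathcal{P}_S$, and this torsor dominates $\Spec R'$. Shrinking again, it dominates every fiber. Then $R'_s\to R_s$ is injective for all $s\in S$, and it is bijective because the graded pieces have equal dimensions. By Noetherian induction, all fibers of $R$ are generated in uniformly bounded level. Nakayama's lemma finishes the proof.\end{proof}

\subsection{Evaluating conformal blocks on $G$-sheaves}

Let $\Sh^p$ and $\Bun^p$ parametrize objects with a trivialization on the formal discs at $p$. Put
$$\cB=\bigoplus_n\cB_n,\qquad\cB_n=\bigoplus_\lambda\bV^\vee_{n\ell,\lambda}\otimes H_{n\ell,\lambda}.$$
An element $\varphi\otimes e$ defines the section $\gamma\mapsto\varphi(\gamma e)$ of $\cD^n$ on $\Bun^p$. In this way $\cB$ is a subalgebra of the section ring, stable under the loop groups at $p$. Its invariants under $G[[z]]^p$ are $A$.

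For $E\in\Bun^p$, the space $H^0(C-p,E(V))\subset\bigoplus_pV((z))$ is a point of the Sato Grassmannian. Its Pl\"ucker coordinates $\tau_I$ lie in $\cB_1$. Indeed, the semi-infinite wedge space is a sum of integrable modules of level $\ell$, and the subspace $V\otimes\cO(C-p)$ defines an invariant functional on it (cf. \cite{bl}). In particular $\cB_1$ has no common zero on $\Bun^p$.

Over an Artinian point of $S_0$, the coordinates $x,y,z$ define a smooth compactification $\tilde C$ of $U$. Every $\varphi\in\bV^\vee_{k,\lambda}$ has the form $\tilde\varphi(\,\cdot\otimes\Omega)$ for a unique $\fg\otimes\cO(U)$-invariant functional
$$\tilde\varphi\quad\text{on}\quad H_{k,\lambda}\otimes\bigotimes_{\text{nodes}}\bH_k.$$
Over $\CC$ this is the factorization theorem. It follows in general because both spaces of functionals are free and commute with base change. For $b=\varphi\otimes e$, loops $\gamma$ at $p$, and sewing data $\sigma$ at the nodes, define
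\begin{equation}\label{value}b(\gamma,\sigma)=\tilde\varphi(\gamma e\otimes\sigma_k).\end{equation}

\begin{lemma}\label{nondeg} Over $\CC$, no nonzero vector of $\bigotimes_{\mathrm{nodes}}\bH_\ell$ is killed by all the functionals $\tilde\varphi(e\otimes\cdot\,)$.\end{lemma}
\begin{proof} The common kernel is stable under $\fg\otimes\cO(U)$. By density it is stable under the loop algebras of all the branches. It is therefore a sum of some of the irreducible summands, which are indexed by the weights at the nodes. But for any such weights, some choice of $\lambda$ gives a nonzero block on $\tilde C$. This is because each component contains a point of $p$, fusion products are nonzero, and by factorization adding a handle does not decrease the dimension.\end{proof}

\begin{proposition}\label{theta} The line bundle $\cD$ extends to $\Sh$. The elements of $\cB$ extend to $\Sh^p$, and $\cB_1$ has no common zero there. At a closed point with a trivialization on $U$, the resulting morphism $\Sh^p\to\Proj\cB$ is given by (\ref{value}).\end{proposition}
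\begin{proof} By equivariance, it suffices to work near a closed point $q$ of an affine atlas $Q$, with a chosen trivialization at $p$. Let $Q^\circ$ be the locus of $G$-bundles. Let $\fm$ be the maximal ideal of the image of $q$ in $S_0$, and let $Q_N\subset Q$ be defined by $\fm^N$. We may assume $Q_1$ is integral.

Over $Q_1$ the charts extend $E$ to $\tilde C$, so $E$ is trivial on $U$ after an \'etale localization. Since $U$ is affine, the trivialization lifts to each $Q_N$. Thus (\ref{value}) defines regular functions on $Q_N$.

On $Q_N\cap Q^\circ$, these functions are the values of the sections $b$, up to the choice of a generator of $\cD$. To see this, take an Artinian point. By (\ref{density}), $\sigma=a\Omega$ for a product $a$ of root elements of $G(U)$. Root elements preserve $\tilde\varphi$, so $b(\gamma,\sigma)=\varphi(a^{-1}\gamma e)$. The loop $a^{-1}\gamma$ represents the given bundle, as required.

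By lemma \ref{nondeg}, some $s\in\cB_1$ has $s(\gamma,\sigma)\neq0$ at $q$. For $b\in\cB_n$, the rational function $b/s^n$ is regular at the generic point of $Q_1$. Write it as $f'/f$, with $f$ nonzero on $Q_1$. Since $Q$ is flat over $S_0$, the function $f$ is a nonzerodivisor on each $Q_N$. Hence
$$f'\equiv f\cdot b(\gamma,\sigma)/s(\gamma,\sigma)^n\pmod{\fm^N}$$
in $\cO_{Q,q}$, for every $N$. By Krull's theorem, $b/s^n$ is regular at $q$, with the stated value.

Since $\cB_1$ generates $\cD$ on $Q^\circ$, it follows that $s$ generates $\cD$ on $Q^\circ$ near $q$. So the reflexive extension of $\cD$ is free near $q$, with generator $s$.\end{proof}

\begin{proposition}\label{finitefibers} The morphism $\Sh^p\to\Proj\cB$ has finite fibers on $\CC$-points.\end{proposition}
\begin{proof} Suppose $(\gamma,\sigma)$ and $(\gamma',\sigma')$ define the same functional $\epsilon\neq0$ on $\cB_1$, up to a scalar. Let $J\subset\cO(\tilde C-p)$ be the ideal of functions vanishing to a high order at the preimages of the nodes, so that $\fg\otimes J$ kills $\sigma_\ell$ and $\sigma'_\ell$. Then $\epsilon$ is an eigenvector of every
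$$\xi\in\Ad\gamma^{-1}(\fg\otimes J)\quad\text{and every}\quad\eta\in\Ad\gamma'^{-1}(\fg\otimes J).$$
So the commutator of $\xi$ and $\eta$ in the central extension kills $\epsilon$.

For $a,b\in\cO(\tilde C-p)$, apply this to the pairs $(a\xi,b\eta)$ and $(\xi,ab\eta)$. They have the same bracket in the loop algebra, so their central terms are equal. This gives
$$\sum_p\mathrm{Res}\,(\xi,\eta)\,b\,da=0.$$
The forms $b\,da$ span the differentials on $\tilde C-p$. By the strong residue theorem, $(\xi,\eta)\in\cO(\tilde C-p)$. It follows that $\Ad(\gamma'\gamma^{-1})$ has entries in $\cO(U)$.

The loops with this property form finitely many cosets of $G(U)$, because the center $Z(G)$ and the group $H^1(U,Z(G))$ are finite. So, after changing the trivialization on $U$, there are finitely many possibilities for $\gamma'$. For each of them, $\epsilon$ determines $\sigma'$ by lemma \ref{nondeg}.\end{proof}

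\subsection{The nonvanishing locus of a conformal block}

Let $0\neq s\in A_n$ with $n>0$. Let $Z$ be the stack of $G$-sheaves at which $s$ is nonzero, with a frame at each point of $p$. It is a $G^p$-torsor over the open substack $\{s\neq0\}$ of $\Sh$. The next result is the main step.

\begin{proposition}\label{affine} The stack $Z$ is an affine scheme of finite type, and $\cO(Z)^{G^p}$ is the degree zero part $A_{(s)}$ of $A[1/s]$.\end{proposition}
\begin{proof} \textbf{Step 1: a connection.} Let $G_1$ be the kernel of $G[[z]]^p\to G^p$. For $\xi\in\bigoplus_p\fg((z))/\fg[[z]]$, the ratio $(\xi s)/s$ lies in $\cB_{(s)}$. By the residue pairing, these ratios define a map
$$\Spec\cB_{(s)}\to\bigoplus_p\fg[[z]]\,dz.$$
Divide it by the level $n\ell$. Since $s$ is invariant, the formula for the adjoint action on the central extension shows that the map is equivariant for the gauge action on connections. The group $G_1$ acts simply transitively on connections on the formal discs. Therefore
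$$\Spec\cB_{(s)}=G_1\times Y,\qquad Y=\Spec(\cB^{G_1})_{(s)},$$
and $Z$ is identified with the preimage of $\{1\}\times Y$ in $\Sh^p$. In particular, objects of $Z$ have canonical formal trivializations at $p$. So they have no automorphisms, and $Z$ is an algebraic space.

The algebra $\cB^{G_1}=\bigoplus\bV^\vee_{k,\lambda}\otimes V_\lambda$ is finitely generated, since its highest weight vectors form a Veronese subalgebra of $R$. Thus $Y$ is of finite type. By proposition \ref{finitefibers}, the map $Z\to Y$ is locally quasi-finite.

\textbf{Step 2: $Z$ is separated.} Let $O$ be the local ring of a smooth curve at a point, with fraction field $F$. Take two $O$-points of $Z$ which agree over $F$. We may assume $C_F$ is smooth, as this is a dense open condition. The isomorphism over $F$ is the identity in the formal trivializations at $p$. Since $p$ meets every component of the special fiber, the isomorphism is regular at the generic points of that fiber. It extends over $C^\sm$ by normality, and it preserves the sewing data by lemma \ref{rigid}.

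Let $Y'$ be the normalization of the closure of the image of $Z$ in the function field of $Z$. It is affine and finite over $Y$. By Zariski's main theorem, $Z\to Y'$ is an open immersion.

\textbf{Step 3: $Z=Y'$.} Any closed point of $Y'$ is the special point of a map $\Spec O\to Y'$ whose generic point lies in $Z$ and has $C_F$ smooth. The generic point is a $G$-bundle $E$ on $C_F$, trivialized over $F[[z]]$ at $p$, at which all of $\cB_{(s)}$ takes values in $O$. In particular $\tau_I^n/s\in O$ for every $I$. So the valuations of the Pl\"ucker coordinates are bounded below, and one of them, $\tau_I$, has least valuation.

Here $I$ is a set of monomial basis vectors of $\bigoplus_pV((z))$, containing all those of sufficiently negative degree. In the chart $\tau_I\neq0$ of the Grassmannian, the space $H^0(C_F-p,E(V))$ has a basis
$$w_a=e_a+\sum_{b\notin I}c_{ab}e_b\qquad(a\in I).$$
Up to sign, each $c_{ab}$ is a ratio $\tau_{I'}/\tau_I$, so it lies in $O$.

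Let $\eta$ be a generic point of the special fiber, and choose a point of $p$ on its component. A function on $C_F-p$ is regular at $\eta$ exactly when its expansion at this point lies in $O((z))$. Take the monomials $e_a$ of one very negative degree at this point. The corresponding $w_a$ restrict to a basis of $V\otimes O((z))$, and all other $w_a$ are combinations of these with coefficients regular at $\eta$. Thus the $\cO_{C,\eta}$-span of all the $w_a$ is a lattice, and it agrees with the standard lattice at every point of $p$ on this component.

In the formal trivialization the reduction of structure group to $G$ is constant. Since $\mathrm{GL}(V)/G$ is affine, the reduction is therefore regular at $\eta$. So $E$ extends over every $\eta$, and then over the regular surface $C^\sm$ by \cite{cts}.

The $w_a$ are regular on $C^\sm-p$. Hence the matrix comparing the given trivialization with a trivialization over $O[[z]]$ has entries in $O((z))\cap F[[z]]=O[[z]]$. So the formal trivializations extend as well. By theorem \ref{stackthm}(4) we obtain an $O$-point of $\Sh^p$. Its image in the separated scheme $\Proj\cB$ is the given arc in $\{1\}\times Y$. It therefore lies in $Z$, and $Z=Y'$.

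\textbf{Step 4: invariants.} An invariant function $f$ on $Z$ is integral over $\cO(Y)$. Applying the Reynolds operator, it is integral over $A_{(s)}$. For large $j$, the rational section $s^jf$ is then integral over $A$, so it is regular on the normal stack $\Sh$. Restricting to $\Bun$ gives $s^jf\in A$.\end{proof}

Let $\Sh^+$ be the union of the open substacks $\{s\neq0\}$. By propositions \ref{fg} and \ref{affine}, it is of finite type, and $\Sh^+\to\Proj A$ is a good moduli space morphism onto a projective $S_0$-scheme.

\subsection{Conclusion of proof of theorem \ref{mainthm}}

\begin{proposition}\label{hm} A $G$-sheaf $\cE$ on a stable curve $C_0$ is semistable if and only if it lies in $\Sh^+$.\end{proposition}
\begin{proof} By (\ref{value}), for any $p$ and any trivialization on $U$, an element $s\in A_n$ is given by a homogeneous polynomial of degree $n$ in the Pl\"ucker vector. This polynomial is invariant under constant changes of trivialization. So every $s$ of positive degree vanishes at an unstable $G$-sheaf.

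Conversely, suppose $\cE\notin\Sh^+$. Put $O=\CC[[q]]$ and $F=\CC((q))$. The stack $\Sh(C_0)$ is irreducible and meets $\Sh^+$. So $\cE$ is the special fiber of a family over $O$, on the constant curve $C_0$, whose generic fiber lies in $\Sh^+$. Now use properness of $\Proj A$ and semistable reduction for the affine quotients of proposition \ref{affine}. After a finite extension, we get a second family with the same generic fiber, whose special fiber lies in $\Sh^+$.

Trivialize both families on $U\times\Spec O$. They differ by an element $\delta\in G(\cO(U)\otimes F)$, which defines a map from $U$ to the affine Grassmannian $G(F)/G(O)$. Enlarge $p$ so that each component of $U$ maps into one orbit $G(O)q^\nu$, and so that this map lifts to an element $a\in G(\cO(U)[q])$. Then $\delta=aq^\nu b$ with $b\in G(\cO(U)\otimes O)$. Changing the two trivializations, we may assume $\delta=q^\nu$ on each component.

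Let $w$ and $w'$ be Pl\"ucker vectors of the two families, defined over $O$ and nonzero modulo $q$. Then $q^\nu w=q^cw'$ up to a unit, for some integer $c$. Choose $s\in A_n$ with $s(w')$ a unit. Then $s(w)=s(q^\nu w)$ has valuation $nc$. It vanishes at $q=0$, so $c>0$. Hence the components of $w$ of nonpositive $\nu$-weight vanish modulo $q$. This says that $\nu$ destabilizes $\cE$.\end{proof}

Thus $\Sh^{ss}=\Sh^+$. The morphisms $\Sh^{ss}\to\Proj A$ are canonical, so they descend to $\Mg$. The family $\Proj\cA$ is flat because the $\bV_k^\vee$ are locally free. Good moduli spaces commute with arbitrary base change and are universal for maps to algebraic spaces \cite{alper}. This gives the corepresentability over every $S$. It also shows that each fiber of $\Proj\cA$ is locally a reductive quotient of an irreducible normal variety with rational singularities. So the fiber has the same properties \cite{boutot}.\qed

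\section{Toroidal families and minimality}\label{toroidal}

Let $S$ be normal and $C\to S$ generically smooth. We call a $G$-bundle on $C^\sm$ \emph{toroidal} if, \'etale locally at each node, it is glued from trivial bundles on $D_x$ and $D_y$ by an element $\tau\in T(\cO_S[1/t])$ such that
$$\alpha_1(\tau)^{-1},\ \dots,\ \alpha_r(\tau)^{-1},\ t\,\theta(\tau)$$
are regular on $S$. The universal such gluing lives over the affine toric variety of the cone over an alcove. By lemma \ref{globalize}, after a smooth base change it occurs in a family of stable curves, near the torus-fixed point.

\begin{proposition}\label{criterion} A toroidal bundle underlies a $G$-sheaf near a closed point $s\in S$ if and only if, at each node, there is an $i$ such that $(\ell\varpi_j-\ell\varpi_i)(\tau)$ is regular at $s$ for all $j$.\end{proposition}
\begin{proof} Suppose such an $i$ exists. By normality, $\mu(\tau)$ is regular for every dominant weight $\mu$ of $L_i$. Every diagonal entry of $\tau t^d$ on $W_\mu$ is a regular multiple of $\mu(\tau)$. So $\tau t^d\in M_i(S)$ is a chart. These charts glue by lemma \ref{rigid}.

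Conversely, suppose the bundle underlies a $G$-sheaf. By proposition \ref{normalform}, some component $\sigma_{\ell,\ell\varpi_i}$ is nonzero at $s$. Take any arc through $s$ whose generic curve is smooth, and choose $j$ to minimize the valuation of $(\ell\varpi_j)(\tau)$. By the first paragraph and lemma \ref{rigid}, along this arc $\sigma_\ell=\tau t^d/(\ell\varpi_j)(\tau)$. Its entries on $H_{\ell,\ell\varpi_i}$ are divisible by $(\ell\varpi_i-\ell\varpi_j)(\tau)$, so $i$ also minimizes the valuation. This holds for every such arc, and regularity follows from normality.\end{proof}

\begin{proof}[Proof of theorem \ref{minthm}] Apply proposition \ref{criterion} to the universal gluing at the torus-fixed point. Every toroidal family is a family of $G$-sheaves exactly when some $\varpi_i$ is \emph{largest}, in the sense that each $\varpi_i-\varpi_j$ is a nonnegative rational combination of $\alpha_1,\dots,\alpha_r$.

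We use Bourbaki's numbering. In type $C_n$ we have $\varpi_j=\varepsilon_1+\dots+\varepsilon_j$, so $\varpi_n$ is largest. In type $G_2$, in the basis of simple roots, $\varpi_1=(2,1)$ and $\varpi_2=(\frac32,1)$. In type $F_4$ the nonzero vertices are
$$(1,\tfrac32,2,1),\quad(1,2,\tfrac83,\tfrac43),\quad(1,2,3,\tfrac32),\quad(1,2,3,2).$$
So there is a largest vertex in these cases too.

Now let $i\neq0$ be a vertex whose removal leaves the affine Dynkin diagram connected. Then $L_i$ is simple, so its fundamental coweight attached to $\alpha_0$ is positive on $\varpi_j-\varpi_i$ for every $j\neq i$. This coweight is a negative multiple of the fundamental coweight $\omega_i^\vee$ of $G$. Hence no $\varpi_j$ with $j\neq i$ can be largest. In types $A_n$ $(n\geq2)$, $B_n$ $(n\geq3)$, $D_n$ and $E_n$ there are at least two such vertices $i$, so there is no largest vertex.\end{proof}

\end{document}
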